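\documentclass[11pt,letterpaper,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cl}{\mathsf{c}}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Consecutive Dirichlet eigenvalue ratios]{Consecutive Dirichlet eigenvalue ratios below the Payne--P\'olya--Weinberger constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\lambda_m(\Omega)$ be the $m$th Dirichlet eigenvalue of a bounded open set $\Omega\subset\R^N$, $N\geq3$, and put $\nu=N/2-1$. The Payne--P\'olya--Weinberger inequality bounds $\lambda_{m+1}/\lambda_m$ by $1+4/N=1+N/(\nu+1)^2$. We prove that, for every $m$,
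$$
\frac{\lambda_{m+1}(\Omega)}{\lambda_m(\Omega)}\leq1+\frac{N}{\nu^2+\nu^{4/3}}.
$$
This improves the classical constant, uniformly in the index, for every $N\geq21$. The conjectured optimal value, that of the ball, has the same form with $(1.237\ldots+o(1))\nu^{4/3}$ in place of $\nu^{4/3}$. Hence the optimal constant lies below $1+4/N$ by an amount of exact order $N^{-5/3}$. We also show that the conjectured bound is false for minimal submanifolds of large dimension. The Euclidean conjecture itself is not settled here.
\end{abstract}

\maketitle

\section{Introduction}

For a nonempty bounded open set $\Omega\subset\R^N$, we denote by
$0<\lambda_1(\Omega)\leq\lambda_2(\Omega)\leq\cdots$ the eigenvalues of the
Dirichlet Laplacian, repeated according to multiplicity. No regularity of
$\partial\Omega$ is assumed. We write $j_{s,q}$ for the $q$th positive zero of
the Bessel function $J_s$, and set
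\[
 \nu:=\frac N2-1,\qquad
 \gamma_N:=\frac{j_{\nu+1,1}^2}{j_{\nu,1}^2},\qquad
 \Gamma_N:=\sup_{m\geq1}\ \sup_{\Omega\subset\R^N}
 \frac{\lambda_{m+1}(\Omega)}{\lambda_m(\Omega)}.
\]
The ratio $\lambda_2/\lambda_1$ of a ball equals $\gamma_N$, so
$\Gamma_N\geq\gamma_N$. In 1956 Payne, P\'olya, and Weinberger \cite{PPW}
proved the planar case of
\begin{equation}\label{eq:ppw}
 \frac{\lambda_{m+1}(\Omega)}{\lambda_m(\Omega)}\leq1+\frac4N
 =1+\frac{N}{(\nu+1)^2}\qquad(m\geq1);
\end{equation}
for general $N$, see \cite{Thompson,AshbaughSurvey}. They also raised the
question of the best constant, which in dimension $N$ takes the following form
\cite{Thompson,AshbaughProblems}.

\begin{conjecture}\label{conj:ppw}
For every $N\geq2$, one has $\Gamma_N=\gamma_N$.
\end{conjecture}

Ashbaugh and Benguria proved $\lambda_{m+1}/\lambda_m\leq\gamma_N$ for $m=1$
\cite{AB1992} and for $m=2,3$ \cite{AB1993}. Their result for $m=2,3$
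suggested the stronger inequality $\lambda_{2m}/\lambda_m\leq\gamma_N$, which
He, Tang, and Zhang \cite{HTZ} disproved in the plane for every $m\geq3$. The
case $m=4$ of the consecutive problem was recently settled by Song and Zhang
\cite{SongZhang} and by Shi \cite{Shi}. Huang, Song, Zhou, and Zou \cite{HSZZ}
then proved Conjecture~\ref{conj:ppw} for $N=2$. For $N\geq3$, we know of no
bound for $\Gamma_N$ in the literature better than \eqref{eq:ppw}. The
inequalities of Hile--Protter and Yang (see \cite{AshbaughSurvey}) do not
provide one, since they reduce to \eqref{eq:ppw} when
$\lambda_1=\cdots=\lambda_m$.

Our main result is the following bound.

\begin{theorem}\label{thm:main}
Let $N\geq3$. For every bounded open set $\Omega\subset\R^N$ and every
$m\geq1$,
\begin{equation}\label{eq:main}
 \frac{\lambda_{m+1}(\Omega)}{\lambda_m(\Omega)}
 \leq1+\frac{N}{\nu^2+\nu^{4/3}}.
\end{equation}
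The right-hand side is smaller than $1+4/N$ exactly when $N\geq21$.
\end{theorem}

The exponent $4/3$ is optimal, and the theorem determines the order of the
second term of $\Gamma_N$.

\begin{corollary}\label{cor:order}
Define $\theta_N$ by $\Gamma_N=1+N/(\nu^2+\theta_N\nu^{4/3})$. Then
\[
 1\leq\theta_N\leq\theta_*+O(N^{-1/3}),\qquad\theta_*=1.2371\ldots.
\]
In particular, $1+4/N-\Gamma_N$ is of exact order $N^{-5/3}$ as $N\to\infty$.
\end{corollary}

On this scale \eqref{eq:ppw} gives only $\liminf\theta_N\geq0$, while
Conjecture~\ref{conj:ppw} predicts $\theta_N\to\theta_*$. Thus
Theorem~\ref{thm:main} asymptotically covers more than four fifths of the
distance between the two. It does not prove the conjecture.

Inequality \eqref{eq:ppw} remains true on $N$-dimensional minimal submanifolds
of Euclidean spaces \cite{ChenCheng,EHI}. Our second result shows that the
conjectured inequality does not, so any proof of it must distinguish flat space
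from minimal submanifolds.

\begin{theorem}\label{thm:minimal}
For every sufficiently large $N$, there is a smooth compact connected
$N$-dimensional minimal submanifold with boundary of a Euclidean space whose
Dirichlet eigenvalues satisfy $\lambda_{m+1}/\lambda_m>\gamma_N$ for
$m=N(N+1)/2$.
\end{theorem}

The proof of Theorem~\ref{thm:main} compares an arbitrary Dirichlet gap with the
first \emph{Robin} gap of the ball. We multiply a spinor-valued combination of
the first $m$ eigenfunctions by a radial vector field acting through Clifford
matrices. A topological obstruction produces one center at which all the
orthogonality conditions hold, whatever the value of $m$. The price is a
spin--orbit term in the energy. It is absorbed by the angular kinetic energy
provided that the squared length of the field never exceeds $(N-1)/(N+1)$, and
this restriction selects the Robin parameter.

Several ingredients come from earlier work. The quotient of Bessel functions is
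a Robin version of the one in \cite{AB1992}, and the second-moment estimate is
modeled on Chiti's \cite{Chiti}. The use of a quadratic-form inequality valid for
all $H^1$ functions follows Song and Zhang \cite{SongZhang}, who build on Li,
Tang, and Zhang \cite{LTZ}. For $N=2$, our choice of center is the
winding-number argument of \cite{HSZZ}. Its extension to higher dimensions rests
on the obstruction of Atiyah, Bott, and Shapiro \cite{ABS}, which also underlies
the gap estimates of Vafa and Witten \cite{VafaWitten} and the Clifford spectrum
studied by Loring \cite{Loring}. We give a direct proof of what we need.

Section~\ref{sec:robin} contains the one-dimensional estimates.
Section~\ref{sec:clifford} constructs the trial function, and
Section~\ref{sec:all} proves Theorem~\ref{thm:main} and
Corollary~\ref{cor:order}. Theorem~\ref{thm:minimal} is proved in
Section~\ref{sec:minimal}. The two numerical values of the Airy function that we
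use are certified in the appendix.

\section{Certified bounds for Robin eigenvalues of the ball}\label{sec:robin}

We use the standard ground-state identity. If $\varphi>0$ solves
$\varphi''=W\varphi$ on $[a,b]$, then every real $y\in H^1(a,b)$ satisfies
\begin{equation}\label{eq:gs}
 \int_a^b\bigl(y'^2+Wy^2\bigr)
 =\int_a^b\varphi^2\Bigl|\Bigl(\frac y\varphi\Bigr)'\Bigr|^2
 +\Bigl[\frac{\varphi'}{\varphi}\,y^2\Bigr]_a^b.
\end{equation}

\begin{lemma}\label{lem:airy}
Let $\ell>0$, and let $y\in H^1(0,\infty)$ have bounded support. Then
\begin{align}
 \int_0^\infty\Bigl(y'^2+\bigl(\ell^3x-\tfrac{31}{20}\ell^2\bigr)y^2\Bigr)\dd x
 &\geq-\tfrac{77}{100}\,\ell\,y(0)^2,\label{eq:airy1}\\
 \int_0^\infty\Bigl(y'^2+\bigl(\ell^3x+\tfrac{7}{25}\ell^2\bigr)y^2\Bigr)\dd x
 &\geq\tfrac{43}{50}\,\ell\,y(0)^2.\label{eq:airy2}
\end{align}
\end{lemma}

\begin{proof}
The largest zero of $\Ai$ is $-2.338\ldots$ \cite[\S9.9]{DLMF}. For $s=-31/20$
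and $s=7/25$, we may therefore apply \eqref{eq:gs} with
$\varphi(x)=\Ai(\ell x+s)$. The integral is at least
$-\ell\,y(0)^2\Ai'(s)/\Ai(s)$, and Lemma~\ref{lem:values} gives the stated
constants.
\end{proof}

Let $N\geq3$ and $\tau>0$. For $s>0$, the function $xJ_s'(x)/J_s(x)$ decreases
from $s$ to $-\infty$ on $(0,j_{s,1})$. Hence there are unique
$\alpha\in(0,j_{\nu,1})$ and $\beta\in(0,j_{\nu+1,1})$ with
\[
 \alpha J_\nu'(\alpha)+\tau J_\nu(\alpha)=0,\qquad
 \beta J_{\nu+1}'(\beta)+\tau J_{\nu+1}(\beta)=0.
\]
The numbers $\alpha^2$ and $\beta^2$ are the first two eigenvalues of the unit
ball with the boundary condition $\partial_ru+(\nu+\tau)u=0$. For $t\leq0$, put
\[
 z(t):=\frac{J_\nu(\alpha e^t)}{J_\nu(\alpha)},\qquad
 \psi(t):=\frac{J_{\nu+1}(\beta e^t)}{J_{\nu+1}(\beta)}.
\]
These functions are positive. Together with their derivatives, they decay
exponentially at $-\infty$, and
\begin{equation}\label{eq:odes}
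\begin{gathered}
 z''=(\nu^2-\alpha^2e^{2t})z,\qquad
 \psi''=\bigl((\nu+1)^2-\beta^2e^{2t}\bigr)\psi,\\
 z(0)=\psi(0)=1,\qquad z'(0)=\psi'(0)=-\tau.
\end{gathered}
\end{equation}
Note that $(\nu+1)^2-\nu^2=N-1$.

\begin{lemma}\label{lem:moment}
One has $\beta^2/\alpha^2\leq1+N/M$, where
\[
 M:=\frac23(\nu^2-1)+\frac{\alpha^2}{3}
 \left(1+\frac{2(\tau+1)}{\alpha^2-\nu^2+\tau^2}\right)>0.
\]
\end{lemma}

\begin{proof}
Let $I_k:=\int_{-\infty}^0e^{kt}z^2\dd t$ and $y:=e^tz$. Applying
\eqref{eq:gs} with $\varphi=z$ and with $\varphi=\psi$ gives
\begin{align*}
 \int_{-\infty}^0\bigl(y'^2+(\nu^2-\alpha^2e^{2t})y^2\bigr)\dd t+\tau&=I_2,\\
 \int_{-\infty}^0\bigl(y'^2+((\nu+1)^2-\beta^2e^{2t})y^2\bigr)\dd t+\tau&\geq0.
\end{align*}
Subtracting, we find $(\beta^2-\alpha^2)I_4\leq NI_2$.

Put $E:=z'^2-(\nu^2-\alpha^2e^{2t})z^2$. By \eqref{eq:odes},
\[
 E'=2\alpha^2e^{2t}z^2,\qquad
 \bigl(e^{2t}(E-2zz'+2z^2)\bigr)'
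 =\bigl(4-4\nu^2+6\alpha^2e^{2t}\bigr)e^{2t}z^2.
\]
Integration yields $2\alpha^2I_2=E(0)=\alpha^2-\nu^2+\tau^2$ and
$6\alpha^2I_4=4(\nu^2-1)I_2+E(0)+2\tau+2$. Hence $\alpha^2I_4/I_2=M$, and the
lemma follows.
\end{proof}

We call a pair $(\tau,B)$ \emph{admissible} if $B\geq\beta^2$ and if, with
\[
 \kappa:=\frac{(N-1)B-(N+1)\alpha^2}{2},\qquad
 \mu:=\nu^2+2\nu+\frac12,
\]
every $y\in H^1(0,\infty)$ with bounded support satisfies
\begin{equation}\label{eq:exterior}
 \int_0^\infty\bigl(y'^2+(\kappa e^{2t}-\mu)y^2\bigr)\dd t\geq\tau\,y(0)^2.
\end{equation}

\begin{proposition}\label{prop:certificate}
For every $N\geq21$, there is an admissible pair $(\tau,B)$ with
$B/\alpha^2<1+N/(\nu^2+\nu^{4/3})$.
\end{proposition}

\begin{proof}
All decimals in this proof are exact rational numbers. Set
\begin{gather*}
 \ell:=\bigl(2\nu^2-\tfrac12\bigr)^{1/3},\qquad
 \tau:=\tfrac12+0.77\ell,\\
 M_1:=\nu^2+\tfrac{19}{30}\ell^2,\qquad
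 B:=\alpha^2\Bigl(1+\frac N{M_1}\Bigr).
\end{gather*}
Since $\nu\geq19/2$, we have $\ell^3\geq180$ and $\ell>5.6$. Moreover,
\[
 \frac{(\frac{19}{30}\ell^2)^3}{\nu^4}
 =4\Bigl(\frac{19}{30}\Bigr)^3\Bigl(1-\frac1{4\nu^2}\Bigr)^2
 \geq4\Bigl(\frac{19}{30}\Bigr)^3\Bigl(\frac{360}{361}\Bigr)^2>1.
\]
Thus $M_1>\nu^2+\nu^{4/3}$, and it remains to prove admissibility.

We first bound $\alpha$ from below. The function $u(r):=r^{1/2}J_\nu(\alpha r)$
satisfies $-u''+\frac12\ell^3r^{-2}u=\alpha^2u$, $u(0)=0$, and
$u'(1)=-0.77\ell\,u(1)$. Since $r^{-2}\geq1+2(1-r)$,
\[
 \alpha^2\int_0^1u^2\dd r
 \geq\int_0^1\Bigl(u'^2+\tfrac12\ell^3u^2+\ell^3(1-r)u^2\Bigr)\dd r
 +0.77\ell\,u(1)^2.
\]
Apply \eqref{eq:airy1} to $y(x)=u(1-x)$, extended by zero for $x>1$. This gives
\begin{equation}\label{eq:alpha}
 \alpha^2\geq A:=\tfrac12\ell^3+1.55\ell^2=\nu^2-\tfrac14+1.55\ell^2.
\end{equation}

Next we show that $B\geq\beta^2$. Write $3M=2\nu^2-2+\Phi(\alpha^2)$, where
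\[
 \Phi(x):=x+\frac{2(\tau+1)x}{x-\nu^2+\tau^2}.
\]
We have $A-\nu^2+\tau^2=\ell(2.1429\ell+0.77)>2\ell^2$, while $\tau+1<2\ell$ and
$\nu^2<\ell^3$. Therefore
$\Phi'(x)\geq1-2(\tau+1)\nu^2/(4\ell^4)>0$ for $x\geq A$, and
\[
 \Phi(\alpha^2)\geq\Phi(A)
 =A+\frac{0.77\ell+1.5}{2.1429\ell+0.77}\,(\ell^2+3.1\ell)
 >A+0.35(\ell^2+3.1\ell).
\]
It follows that $3M>3\nu^2+1.9\ell^2+1.085\ell-2.25>3M_1$. By
Lemma~\ref{lem:moment}, $B>\beta^2$.

Finally, we verify \eqref{eq:exterior}. Since $N(N-1)/2=2\nu^2+3\nu+1$,
\[
 \kappa=\frac{\alpha^2}{M_1}K,\qquad
 K:=\nu^2+3\nu+1-\tfrac{19}{30}\ell^2.
\]
Here $K>0$, because $\ell^2<2\nu^2/5.6$. Put
$\delta:=A-M_1=\frac{11}{12}\ell^2-\frac14>0$. By \eqref{eq:alpha},
\[
 \kappa\geq K+\delta-\frac{\delta(M_1-K)}{M_1},\qquad
 M_1-K=\tfrac{19}{15}\ell^2-3\nu-1.
\]
We claim that $\delta(M_1-K)\leq\nu M_1$. This is clear if $M_1\leq K$.
Otherwise
\[
 \delta(M_1-K)\leq\tfrac{209}{180}\ell^4-\tfrac{11}{4}\nu\ell^2
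 \leq\nu^3\leq\nu M_1,
\]
since
$\nu^3+\frac{11}4\nu\ell^2\geq\sqrt{11}\,\nu^2\ell\geq\frac32\ell^4$.
Consequently,
\[
 \kappa\geq K+\delta-\nu=\nu^2+2\nu+\tfrac34+\tfrac{17}{60}\ell^2
 >\mu+\tfrac7{25}\ell^2.
\]
In particular $2\kappa>\ell^3$, so
$\kappa e^{2t}-\mu\geq\ell^3t+\frac7{25}\ell^2$ for $t\geq0$. Now
\eqref{eq:exterior} follows from \eqref{eq:airy2}, because
$0.86\ell-\tau=0.09\ell-0.5>0$.
\end{proof}

\section{A spinor-valued trial function}\label{sec:clifford}

Fix Hermitian matrices $\cl_1,\ldots,\cl_N$ on a space $S=\C^d$ such that
\[
 \cl_i\cl_j+\cl_j\cl_i=2\delta_{ij}I.
\]
Such matrices exist for every $N$; one may use tensor products of Pauli
matrices. For $\xi\in\R^N$, put $\cl(\xi):=\sum_i\xi_i\cl_i$, so that
$\cl(\xi)^2=|\xi|^2I$. For $w\in H^1(\R^N;S)$ and $\lambda\in\R$, define
\[
 q_\lambda[w]:=\int_{\R^N}\bigl(|\nabla w|^2-\lambda|w|^2\bigr)\dd x.
\]
Functions in $H_0^1(\Omega;S)$ are always extended by zero.

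\subsection{Choice of the center}

\begin{lemma}\label{lem:center}
Let $X_1,\ldots,X_N$ be continuous maps from $\R^N$ to the Hermitian $m\times m$
matrices. Suppose that $X_i(a)+(a_i/|a|)I\to0$ as $|a|\to\infty$, for every $i$.
Then
\[
 T(a):=\sum_{i=1}^NX_i(a)\otimes\cl_i
\]
is singular for some $a\in\R^N$.
\end{lemma}

\begin{proof}
Suppose that $T(a)$ is always invertible. Let $\mathcal M$ be the real vector
space of matrices $\sum_iY_i\otimes\cl_i$ with $Y_i$ Hermitian, and let
$T_\infty(a):=-I\otimes\cl(a/|a|)$. This matrix is unitary, and
$\|T-T_\infty\|<1$ outside some ball $\{|a|<R\}$. There, all convex combinations
of $T$ and $T_\infty$ are invertible. Using a cutoff, we may thus assume that
$T=T_\infty$ for $|a|\geq2R$. After a uniform approximation, we may further assume
that $T$ is a smooth map from $\{|a|\leq3R\}$ to the invertible elements of
$\mathcal M$, equal to $T_\infty$ near the boundary.

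Put $\Sigma:=T(T^2)^{-1/2}$, $\omega_0:=\cl_1\cdots\cl_N$, and
$\omega:=I\otimes\omega_0$. Then $\Sigma$ is smooth and $\Sigma^2=I$, so
$\Sigma$ anticommutes with $\mathrm d\Sigma$. Since
$\omega T=(-1)^{N-1}T\omega$, we also have
$\omega\Sigma=(-1)^{N-1}\Sigma\omega$. Conjugation by $\Sigma$ therefore changes
the sign of the matrix-valued form $\omega\,(\mathrm d\Sigma)^{\wedge N}$, whose
trace must vanish. In other words,
\[
 \Theta:=\tr\bigl(\omega\,\Sigma\,(\mathrm d\Sigma)^{\wedge(N-1)}\bigr)
\]
is closed. By Stokes' theorem, its integral over the sphere $|a|=3R$ is zero.

On this sphere $\Sigma=T_\infty$. Let $(e_1,\ldots,e_N)$ be a positively oriented
orthonormal basis with $e_1=a/|a|$. The matrices $\cl(e_i)$ anticommute, and
their ordered product is $\omega_0$. Hence
\[
 \Theta(e_2,\ldots,e_N)=(-1)^N(3R)^{1-N}(N-1)!\,m\,\tr(\omega_0^2).
\]
Since $\omega_0^2=\pm I$, the restriction of $\Theta$ to the sphere is a nonzero
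constant multiple of the area form. This is a contradiction.
\end{proof}

\subsection{The angular estimate}

Let $U(\theta):=\cl(\theta)$ for $\theta\in\Sph^{N-1}$. This matrix is Hermitian
and unitary. Norms in the next lemma are taken in $L^2(\Sph^{N-1})$.

\begin{lemma}\label{lem:angular}
For every smooth $y\colon\Sph^{N-1}\to S$,
\[
 \|\nabla_\theta(Uy)\|^2
 \leq(N-1)\|y\|^2+\frac{N+1}{N-1}\,\|\nabla_\theta y\|^2.
\]
\end{lemma}

\begin{proof}
Let $\nabla_j$ be the $j$th Cartesian component of $\nabla_\theta$, and let
$L_{ij}:=\theta_i\nabla_j-\theta_j\nabla_i$ be the rotation fields. We have
$-\Delta_\theta\theta_j=(N-1)\theta_j$ and
$\nabla_\theta\theta_j\cdot\nabla_\theta y=\nabla_jy$. Since
$\sum_j\theta_j\nabla_j=0$, it follows that
\begin{align*}
 U(-\Delta_\theta)U
 &=-\Delta_\theta+N-1-2\sum_{i,j}\cl_i\cl_j\theta_i\nabla_j\\
 &=-\Delta_\theta+N-1-2\sum_{i<j}\cl_i\cl_jL_{ij}.
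\end{align*}
This operator preserves the space of $S$-valued spherical harmonics of each
degree $k$. It is therefore enough to prove the lemma when $y$ is such a
harmonic, so that $\|\nabla_\theta y\|^2=k(k+N-2)\|y\|^2$.

In that case $Uy$ is the restriction of a polynomial of degree $k+1$. It is thus
a sum of harmonics of degree at most $k+1$, and
\[
 \|\nabla_\theta(Uy)\|^2\leq(k+1)(k+N-1)\|y\|^2
 =\bigl(N-1+k(k+N)\bigr)\|y\|^2.
\]
This proves the claim for $k=0$. For $k\geq1$, use
$(N-1)(k+N)\leq(N+1)(k+N-2)$.
\end{proof}

\subsection{Comparison with the Robin ball}

With $z$ and $\psi$ as in \eqref{eq:odes}, define
\[
 f_*:=\sqrt{\frac{N-1}{N+1}},\qquad
 f(t):=\begin{cases}f_*\,\psi(t)/z(t),&t\leq0,\\ f_*,&t>0,\end{cases}
\]
and put $F(x):=f(\log|x|)\,x/|x|$, with $F(0):=0$. By the power series of the
Bessel functions, $F$ is smooth on the closed unit ball. Hence it is bounded and
Lipschitz on $\R^N$.

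\begin{lemma}\label{lem:monotone}
One has $0<f\leq f_*$ on $\R$.
\end{lemma}

\begin{proof}
The Wronskian $h:=\psi'z-\psi z'$ vanishes at $-\infty$ and at $0$, and
\[
 h'=\bigl(N-1-(\beta^2-\alpha^2)e^{2t}\bigr)z\psi.
\]
The right-hand side is positive near $-\infty$ and changes sign at most once.
Thus $h\geq0$, and $\psi/z$ increases to its value $1$ at $t=0$.
\end{proof}

\begin{proposition}\label{prop:form}
Let $(\tau,B)$ be admissible. Then, for every $w\in H^1(\R^N;S)$,
\[
 q_B[\cl(F)w]\leq q_{\alpha^2}[w].
\]
\end{proposition}

\begin{proof}
Both sides are continuous on $H^1$, so we may take
$w\in C_c^\infty(\R^N\setminus\{0\};S)$. Write
$w(e^t\theta)=e^{-\nu t}y(t,\theta)$. Then
\[
 q_\lambda[w]=\int_\R\int_{\Sph^{N-1}}
 \Bigl(|\partial_ty|^2+|\nabla_\theta y|^2
 +(\nu^2-\lambda e^{2t})|y|^2\Bigr)\dd\theta\dd t.
\]
In these variables $\cl(F)w$ corresponds to $fUy$. Lemmas~\ref{lem:angular}
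and~\ref{lem:monotone} give, for each $t$,
\[
 f^2\|\nabla_\theta(Uy)\|^2\leq(N-1)f^2\|y\|^2+\|\nabla_\theta y\|^2.
\]
The term $\|\nabla_\theta y\|^2$ cancels the angular energy of $w$. Since $U$ is
unitary and independent of $t$, we may now fix $\theta$ and treat each real
component of $y$ separately. It suffices to show that
\begin{align*}
 \mathcal R[y]:={}&\int_\R\bigl(y'^2+(\nu^2-\alpha^2e^{2t})y^2\bigr)\dd t\\
 &-\int_\R\Bigl(\bigl((fy)'\bigr)^2
 +\bigl((\nu+1)^2-Be^{2t}\bigr)f^2y^2\Bigr)\dd t
\end{align*}
is nonnegative for every real $y\in C_c^\infty(\R)$.

On $(-\infty,0)$, write $y=z\chi$, so that $fy=f_*\psi\chi$. We use
$B\geq\beta^2$ and apply \eqref{eq:gs} with $\varphi=z$ and with
$\varphi=\psi$. The contribution of this half-line to $\mathcal R[y]$ is then at
least
\[
 \int_{-\infty}^0(1-f^2)z^2\chi'^2\dd t-(1-f_*^2)\,\tau\,y(0)^2
 \geq-(1-f_*^2)\,\tau\,y(0)^2.
\]
On $(0,\infty)$ we have $f=f_*$. Moreover,
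\[
 \frac{f_*^2B-\alpha^2}{1-f_*^2}=\kappa,\qquad
 \frac{f_*^2(\nu+1)^2-\nu^2}{1-f_*^2}=\frac{(N-1)^2}{2}-\nu^2=\mu.
\]
The contribution of this half-line therefore equals
\[
 (1-f_*^2)\int_0^\infty\bigl(y'^2+(\kappa e^{2t}-\mu)y^2\bigr)\dd t,
\]
which is at least $(1-f_*^2)\,\tau\,y(0)^2$ by \eqref{eq:exterior}. Adding the two
contributions gives $\mathcal R[y]\geq0$.
\end{proof}

\section{The bound for all indices}\label{sec:all}

\begin{proposition}\label{prop:comparison}
Let $N\geq3$, and let $(\tau,B)$ be admissible. Then
$\Gamma_N\leq B/\alpha^2$.
\end{proposition}

\begin{proof}
Fix $\Omega$ and $m$. After a dilation, we may assume that
$\lambda_m(\Omega)=\alpha^2$. Let $u_1,\ldots,u_m$ be real orthonormal
eigenfunctions for $\lambda_1(\Omega),\ldots,\lambda_m(\Omega)$, and define
\[
 X_i(a)_{jk}:=\frac1{f_*}\int_\Omega F_i(x-a)\,u_j(x)u_k(x)\dd x.
\]
As $|a|\to\infty$, we have $F(x-a)+f_*a/|a|\to0$ uniformly on $\Omega$. Hence
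Lemma~\ref{lem:center} applies. It provides a point $a$ and vectors
$s_1,\ldots,s_m\in S$, not all zero, such that
\[
 \sum_{i,k}X_i(a)_{jk}\,\cl_is_k=0\qquad(1\leq j\leq m).
\]
Translate $\Omega$ so that $a=0$, and set
\[
 w:=\sum_{k=1}^mu_ks_k,\qquad v:=\cl(F)w.
\]
Then $v\in H_0^1(\Omega;S)$, and $v\neq0$ because $|v|=|F||w|$. By the choice of
the $s_k$, every component of $v$ is orthogonal to $u_1,\ldots,u_m$. The
variational principle and Proposition~\ref{prop:form} give
\[
 \bigl(\lambda_{m+1}(\Omega)-B\bigr)\|v\|_{L^2}^2
 \leq q_B[v]\leq q_{\alpha^2}[w]
 =\sum_{k=1}^m\bigl(\lambda_k(\Omega)-\alpha^2\bigr)|s_k|^2\leq0.
\]
Thus $\lambda_{m+1}(\Omega)\leq B$.
\end{proof}

The same proof applies to $-\Delta+V$ with bounded $V\geq0$, since $|F|\leq1$
implies $\int V|v|^2\leq\int V|w|^2$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The convex function $\nu^{4/3}-2\nu-1$ is negative at $\nu=0$ and at $\nu=9$,
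since $9^4<19^3$. It is positive at $\nu=19/2$, since $(19/2)^4>20^3$. Hence
$\nu^2+\nu^{4/3}>(\nu+1)^2$ exactly when $N\geq21$. For $N\leq20$, inequality
\eqref{eq:main} follows from \eqref{eq:ppw}. For $N\geq21$, it follows from
Propositions~\ref{prop:certificate} and~\ref{prop:comparison}.
\end{proof}

We recall the large-order expansion of Bessel zeros
\cite[\S10.21(vii)]{DLMF}. For fixed $q$, the quotient $j_{s,q}/s$ has a complete
asymptotic expansion in powers of $s^{-2/3}$. It begins with
$1+2^{-1/3}|a_q|s^{-2/3}$, where $a_q$ is the $q$th zero of $\Ai$. In particular,
there are constants $b_k$ such that
\begin{equation}\label{eq:olver}
 \log j_{s,1}=\log s+\sum_{k=1}^4b_ks^{-2k/3}+O(s^{-10/3}),
 \qquad b_1=1.85575\ldots.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:order}]
Theorem~\ref{thm:main} gives $\theta_N\geq1$. By \eqref{eq:olver},
\[
 \gamma_N-1=\frac2\nu-\frac43b_1\nu^{-5/3}+O(\nu^{-2}),
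 \qquad\text{so}\qquad
 \frac N{\gamma_N-1}=\nu^2+\frac23b_1\nu^{4/3}+O(\nu).
\]
Since $\Gamma_N\geq\gamma_N$, the upper bound holds with $\theta_*=2b_1/3$.
Finally, $1+4/N-\Gamma_N=2\theta_N\nu^{-5/3}+O(\nu^{-2})$.
\end{proof}

\section{Relation to commutator estimates}\label{sec:minimal}

The commutator proof of \eqref{eq:ppw} uses only that the coordinate functions
are harmonic and satisfy $\sum_i|\nabla x_i|^2=N$, together with
$\sum_i|\nabla x_i\cdot\nabla u|^2=|\nabla u|^2$. These facts hold on every
minimal submanifold. Our argument uses flatness through
Lemma~\ref{lem:angular}, which rests on the spacing of the spectrum of the round
sphere. The next example has a slightly wider angular spacing, and this is
enough to violate the conjectured bound.

\begin{proof}[Proof of Theorem~\ref{thm:minimal}]
Let $Z$ be the image of the Veronese map
\[
 \xi\longmapsto\sqrt{\frac N{N-1}}\Bigl(\xi\xi^{\mathsf T}-\frac1NI\Bigr),
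 \qquad\xi\in\Sph^{N-1},
\]
in the space of real symmetric $N\times N$ matrices with the Hilbert--Schmidt
norm. This is an embedded copy of $\R\mathrm P^{N-1}$ in the unit sphere, and its
metric is $2N/(N-1)$ times the round one. Its eigenfunctions are the spherical
harmonics of even degree $2k$, with eigenvalues
\[
 \sigma_k=\frac{N-1}{N}\,k(2k+N-2),\qquad k=0,1,2,\ldots.
\]
The eigenvalue $\sigma_1=N-1$ has multiplicity $N(N+1)/2-1$, and the ambient
coordinates belong to its eigenspace. Consequently, they are harmonic on
\[
 C_\varepsilon:=\{r\zeta:\varepsilon\leq r\leq1,\ \zeta\in Z\},
 \qquad0<\varepsilon<1.
\]
Thus $C_\varepsilon$ is a smooth compact connected minimal submanifold of
dimension $N$ with boundary.

Put $s_k:=(\nu^2+\sigma_k)^{1/2}$. By separation of variables, the Dirichlet
spectrum of $C_\varepsilon$ consists of the Dirichlet eigenvalues
$\Lambda_{k,q}(\varepsilon)$, $q\geq1$, of
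\[
 -y''+s_k^2y=\Lambda e^{2t}y\qquad\text{on }(\log\varepsilon,0),
\]
each counted with the multiplicity of $\sigma_k$. These numbers increase with $k$
and with $q$. By the min--max principle,
$\Lambda_{k,q}(\varepsilon)\to j_{s_k,q}^2$ as $\varepsilon\downarrow0$.

Direct substitution gives $s_0=\nu$, $s_1=\nu+1$, and
\begin{equation}\label{eq:s2}
 s_2^2=\nu^2+4\nu+6-\frac2{\nu+1}
 =\frac{(\nu+1)^4}{\nu^2}\bigl(1+O(\nu^{-3})\bigr).
\end{equation}
Since $s_2=\nu+O(1)$ and $|a_2|>|a_1|$, we have $j_{s_2,1}<j_{\nu,2}$ for large
$N$. For such $N$ and small $\varepsilon$, the three smallest distinct eigenvalues
are therefore $\Lambda_{0,1}<\Lambda_{1,1}<\Lambda_{2,1}$. With $m=N(N+1)/2$, this
shows that
\[
 \frac{\lambda_{m+1}(C_\varepsilon)}{\lambda_m(C_\varepsilon)}
 =\frac{\Lambda_{2,1}(\varepsilon)}{\Lambda_{1,1}(\varepsilon)}
 \longrightarrow\frac{j_{s_2,1}^2}{j_{s_1,1}^2}
 \qquad(\varepsilon\downarrow0).
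\]

By \eqref{eq:s2}, the numbers $\log s_0,\log s_1,\log s_2$ form an arithmetic
progression with step $\log(1+1/\nu)$, up to an error $O(\nu^{-3})$. Taking second
differences in \eqref{eq:olver}, we obtain
\[
 \log j_{s_2,1}-2\log j_{s_1,1}+\log j_{s_0,1}
 =\frac49b_1\nu^{-8/3}+O(\nu^{-3}).
\]
This is positive for large $N$, which means that
$j_{s_2,1}^2/j_{s_1,1}^2>\gamma_N$. Any sufficiently small $\varepsilon$ now gives
the required example.
\end{proof}

\appendix
\section{Exact-arithmetic verification}

\begin{lemma}\label{lem:values}
The Airy function satisfies
\[
 \frac{\Ai'(-31/20)}{\Ai(-31/20)}<\frac{77}{100},
 \qquad
 -\frac{\Ai'(7/25)}{\Ai(7/25)}>\frac{43}{50}.
\]
\end{lemma}

\begin{proof}
By \cite[\S\S9.2(ii), 9.4]{DLMF}, we have $\Ai/\Ai(0)=P-\rho Q$, where
$\rho=-\Ai'(0)/\Ai(0)\in(0.729,0.7291)$ and
\begin{align*}
 P(x)&=1+\frac{x^3}{6}+\frac{x^6}{180}+\frac{x^9}{12960}
 +\frac{x^{12}}{1710720}+\cdots,\\
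 Q(x)&=x+\frac{x^4}{12}+\frac{x^7}{504}+\frac{x^{10}}{45360}
 +\frac{x^{13}}{7076160}+\cdots.
\end{align*}
At $x=-31/20$, the series for $P,Q,P',Q'$ alternate, and their terms decrease in
modulus from the second term on. Each sum therefore lies between its fourth and
fifth partial sums. At $x=7/25$, all terms are positive and successive ratios are
less than $1/100$. The tail after the second term is then less than $1/99$ of that
term. These observations give the following enclosures.
\begin{center}
\begin{tabular}{ccc}
\toprule
 & $x=-31/20$ & $x=7/25$\\
\midrule
$P$  & $(0.4524,\ 0.4526)$   & $(1.0036,\ 1.0037)$\\
$Q$  & $(-1.1100,\ -1.1098)$ & $(0.2805,\ 0.2806)$\\
$P'$ & $(0.9252,\ 0.9254)$   & $(0.0392,\ 0.0393)$\\
$Q'$ & $(-0.0601,\ -0.0597)$ & $(1.0073,\ 1.0074)$\\
\bottomrule
\end{tabular}
\end{center}
At the first point, $P-\rho Q>1.261$ and $P'-\rho Q'<0.97<0.77\cdot1.261$. At the
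second, $0<P-\rho Q<0.8$ and $\rho Q'-P'>0.695>0.86\cdot0.8$.
\end{proof}

\end{document}
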